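\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,graphicx}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thmIntro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\ind}{\mathrel{\rotatebox[origin=c]{90}{$\models$}}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sz}{Sz}

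\title{Groups Interpretable in Equational Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a purely group theoretic criterion for a group not to be interpretable in any equational theory. It applies to every group with trivial positive theory, hence to all acylindrically hyperbolic groups. We also show that no expansion of an acylindrically hyperbolic group is $1$-equational, and that a finitely generated linear or solvable group is equational if and only if it is virtually abelian. By the same method, an infinite field is equational if and only if it is separably closed.
\end{abstract}

\section{Introduction}

Equations in the sense of Srour (see \cite{PS}) are formulas whose instances behave like Zariski closed sets: their finite intersections satisfy the descending chain condition. A theory is equational if equations generate all formulas under boolean operations. Such theories are stable, and they include the theories of modules and of algebraically, separably and differentially closed fields. Stable theories that are not equational have been hard to find. Hrushovski and Srour \cite{HS} built one by coloring the free pseudospace, and Martin-Pizarro and Ziegler \cite{MPZcolors} obtained further examples by varying the coloring.

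The natural examples come from group theory. Sela showed that nonabelian torsion-free hyperbolic groups are stable \cite{SelaStable} and nonequational \cite{SelaEq}. M\"uller and Sklinos \cite{MS} found an elementary criterion for nonequationality and verified it for every group of the form $G*\F_\omega$. Together with Sela's unpublished work on free products \cite{SelaFP}, this covers all nontrivial free products other than $\Z_2*\Z_2$. To our knowledge these are the strongest results so far.

The criterion of \cite{MS} asks for certain tuples with the same complete type, and these are supplied by automorphisms of a free factor. To reach other groups in this way one needs an elementary equivalence between $G$ and $G*\F_\omega$, and for acylindrically hyperbolic groups this is an open problem \cite[Question 1.6]{AF}. The argument is also tied to the language of groups. This matters, because it is not known whether reducts of equational theories are equational \cite[Question 3.10]{Junker}.

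In this paper we remove both restrictions. Recall that a group has \emph{trivial positive theory} if every positive sentence that it satisfies is true in all groups. Our main result is:

\begin{thmIntro}\label{thm:positive}
Let $G$ be a group with a finite index subgroup of trivial positive theory. Then $G$ is not interpretable in any equational theory. In particular, no expansion of $G$ is equational.
\end{thmIntro}

Positive sentences pass to quotients, so the theorem applies to $G*\F_\omega$ simply because this group maps onto $\F_\omega$. By a theorem of Andr\'e and Fruchter \cite[Corollary 1.9]{AF}, it applies to every group with a finite index subgroup that maps onto an acylindrically hyperbolic group. This includes all nonelementary hyperbolic groups, with or without torsion, and all the free products above, with no appeal to \cite{SelaFP}. Further examples, which need not be acylindrically hyperbolic, are given in \cite{CGN,CFH}. Even for free groups, the assertion about expansions appears to be new.

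The groups $G*\F_\omega$ are shown in \cite{MS} to fail equationality already in one variable. This finer statement extends as well.

\begin{thmIntro}\label{thm:acyl}
No expansion of an acylindrically hyperbolic group is $1$-equational.
\end{thmIntro}

Our criterion does not depend on negative curvature, and in two classical classes of groups it gives a complete answer.

\begin{thmIntro}\label{thm:linear}
Let $G$ be a finitely generated group which is linear over some field or virtually solvable. The following are equivalent:
\begin{itemize}
\item[(i)] the first-order theory of $G$ is equational;
\item[(ii)] $G$ is interpretable in an equational theory;
\item[(iii)] $G$ is virtually abelian.
\end{itemize}
\end{thmIntro}

We do not know whether this equivalence holds for all finitely generated groups. Towards this, we prove that any group interpretable in an equational theory has a finite index subgroup with only solvable finite quotients (Theorem \ref{thm:quotients}).

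All these results rest on one principle (Theorem \ref{thm:deform}): in an equational group, a generic deformation of a dominant map is dominant, as it is in algebraic geometry. Applied to an affine group, the principle settles the stable fields conjecture for equational theories.

\begin{thmIntro}\label{thm:fields}
An infinite field is interpretable in an equational theory if and only if it is separably closed.
\end{thmIntro}

That separably closed fields are equational is due to Srour and to Martin-Pizarro and Ziegler (see \cite{MPZfields}). In positive characteristic, the other implication also follows from the recent theorem of Conant, Freitag, Terry and Ye \cite{CFTY} that infinite stable fields of positive characteristic are separably closed. The new case is characteristic zero.

\section{The Criterion}\label{sec:criterion}

In this section we study generic types in equational theories, and we derive from them a condition on word maps in which types no longer appear.

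\medskip\noindent
{\bf Conventions:} We fix a complete theory $T$ with monster model $\M$ and work in $\M^{\eq}$. The letters $M,N$ denote small elementary substructures. Definitions and interpretations may use parameters, and a structure is \emph{interpretable in $T$} if it is interpretable in some model of $T$. We write $a\equiv_A b$ for equality of types over $A$ and $a\ind_A b$ for forking independence.

\begin{definition}
A formula $\varphi(x,y)$ is an \emph{equation} if there is no sequence $(a_i,b_i)_{i<\omega}$ with $\models\varphi(a_i,b_j)$ for all $i<j$ and $\models\neg\varphi(a_i,b_i)$ for all $i$. The theory $T$ is \emph{$n$-equational} if all formulas $\varphi(x,y)$ with $|x|=n$ are boolean combinations of equations, and \emph{equational} if this holds for every $n$.
\end{definition}

Equations are stable formulas, and stability can be tested with $|x|=1$. Hence $1$-equational theories are stable. In particular, their types over models are stationary.

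The next lemma is our only use of equationality in this section. It is a consequence of the description of equations by independence in \cite[Section 3]{MPZcolors}, where a remark of Hrushovski is also credited. We include the short proof.

\begin{lemma}\label{lem:independence}
Suppose that $T$ is equational, or that $T$ is $1$-equational and $a$ is a single element of $\M$. Let $M\prec N$, and assume that
\[
a\ind_M b,\qquad a'\equiv_N a,\qquad a'\ind_N b .
\]
Then $a'b\equiv_M ab$.
\end{lemma}

\begin{proof}
Assume first that $a,b$ are real tuples. As we may enlarge $b$ by elements of $M$, it suffices to show that $(a,b)$ and $(a',b)$ satisfy the same equations $\varphi(x,y)$. Let $(a_i,b_i)_{i<\omega}$ be a Morley sequence in $\tp(ab/N)$. By stationarity, $a_ib_j\equiv_N a'b$ for $i\neq j$. Since $\varphi$ is an equation, $\varphi(a',b)$ implies $\varphi(a,b)$. For the converse, use a Morley sequence in $\tp(a'b/M)$. Its pairs $(a_i,b_j)$ with $i\neq j$ realize $\tp(ab/M)$, because $a\equiv_M a'$ and $a\ind_M b$.

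In general, choose a real representative $\hat a$ of $a$ with $\hat a\ind_{Ma}b$, and then one $\hat b$ of $b$ with $\hat b\ind_{Mb}\hat a$. If $a$ is real, take $\hat a=a$. Then $\hat a\ind_M\hat b$. Take $\hat a'\equiv_N\hat a$ with $\hat a'\ind_N\hat b$, and let $a''$ be the tuple that $\hat a'$ represents. The real case gives $a''b\equiv_M ab$, and stationarity gives $a''b\equiv_N a'b$.
\end{proof}

A subset of a group is \emph{syndetic} if finitely many of its left translates cover the group. Let $\G$ be a group definable in $\M^{\eq}$ over $M$. An element of $\G$ is \emph{generic} over $A\supseteq M$ if every $A$-definable subset of $\G$ containing it is syndetic. We recall the following from \cite[Chapter 5]{Poizat}.

\begin{fact}\label{fact:generics}
Let $T$ be stable and $M\subseteq A\subseteq B$.
\begin{itemize}
\item[(a)] Generic elements over $A$ exist. An element $g$ is generic over $B$ if and only if it is generic over $A$ and $g\ind_A B$.
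\item[(b)] If $g$ is generic over $A$ and $h\in\G\cap\dcl(A)$, then $g^{-1}$, $gh$ and $hg$ are generic over $A$.
\item[(c)] A tuple $(g_1,\dots,g_n)$ is generic in $\G^n$ over $A$ if and only if each $g_i$ is generic over $Ag_1\dots g_{i-1}$.
\item[(d)] Let $\G^0$ be the intersection of the $M$-definable normal subgroups of finite index. It carries a unique global generic type, the \emph{principal} one, which is definable over $M$ and invariant under translation by $\G^0$. Moreover, $(\G^n)^0=(\G^0)^n$.
\item[(e)] A global type in $\G$ that is invariant under all left translations is the only generic type.
\end{itemize}
\end{fact}

For $a,b\in\G^k$ we write $a\star b=a_1b_1a_2b_2\cdots a_kb_k$. In the next lemma $a$ and $b$ need not be independent. We make them so by inserting generic elements between consecutive factors. For $k=1$ this is the device behind the matrices of \cite{MS}. For general $k$ it is familiar in cryptography as Kilian's randomization of a product \cite{Kilian}.

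\begin{lemma}\label{lem:product}
Suppose that $T$ is equational, or that $T$ is $1$-equational, $k=1$ and the domain of $\G$ is $\M$. Let $M\prec N$ and let $a,b\in\G^k$ be such that $a\star b$ is generic over $M$. If $a'\equiv_N a$ and $a'\ind_N b$, then $a'\star b\equiv_M a\star b$.
\end{lemma}

\begin{proof}
Let $e=(e_1,\dots,e_{2k-1})$ be generic in $\G^{2k-1}$ over $Naa'b$, and put $e_0=e_{2k}=1$. Define
\[
\alpha_i=e_{2i-2}^{-1}\,a_i\,e_{2i-1},\qquad
\alpha'_i=e_{2i-2}^{-1}\,a'_i\,e_{2i-1},\qquad
\beta_i=e_{2i-1}^{-1}\,b_i\,e_{2i}.
\]
Then $\alpha\star\beta=a\star b$ and $\alpha'\star\beta=a'\star b$.

Let $\gamma=(\alpha_1,\beta_1,\dots,\beta_{k-1},\alpha_k)$. Its $j$-th entry is a left translate of $e_j$ by an element definable over $Mabe_1\dots e_{j-1}$, and the earlier entries are definable over the same set. So $\gamma$ is generic in $\G^{2k-1}$ over $Mab$. In particular $\gamma\ind_M a\star b$, whence $a\star b$ is generic over $M\gamma$. The same then holds for
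\[
\beta_k=(\alpha_1\beta_1\cdots\alpha_k)^{-1}(a\star b).
\]
Thus $(\gamma,\beta_k)$ is generic in $\G^{2k}$ over $M$, and $\alpha\ind_M\beta$.

Since $e\ind_N aa'b$, there is a model $N'\supseteq Ne$ with $N'\ind_N aa'b$. Then $a'\equiv_{N'}a$ and $a'\ind_{N'}b$, so $\alpha'\equiv_{N'}\alpha$ and $\alpha'\ind_{N'}\beta$. Lemma \ref{lem:independence} yields $\alpha'\beta\equiv_M\alpha\beta$, and the result follows.
\end{proof}

We come to the deformation principle. The point is that genericity is obtained \emph{over the parameters of the deformation}. This is achieved by applying Lemma \ref{lem:product} to all powers of $\G$.

\begin{theorem}\label{thm:deform}
Let $T$ be equational. Let $z,s,s'$ be tuples, independent over $M$, with $s\equiv_M s'$. Let $f_1,h_1,\dots,f_k,h_k$ be $M$-definable functions into $\G$, defined at $(z,s)$, and put
\[
F(z,s',s)=f_1(z,s')\,h_1(z,s)\cdots f_k(z,s')\,h_k(z,s).
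\]
If $F(z,s,s)$ is generic over $Ms$, then $F(z,s',s)$ is generic over $Mss'$.
\end{theorem}

\begin{proof}
Let $\kappa=|T|^+$, and let $(z_j)_{j<\kappa}$ be a Morley sequence in $\tp(z/M)$, independent from $ss'$ over $M$. Put $g_j=F(z_j,s',s)$. Note that $z_jss'\equiv_M zss'$ for all $j$.

Fix a finite set $I\subseteq\kappa$, and choose a model $N\supseteq M\cup\{z_j:j\in I\}$ with $N\ind_M ss'$. Then $s\equiv_N s'$ and $s'\ind_N s$. For $i\le k$, consider the following elements of the group $\G^I$:
\[
a_i=(f_i(z_j,s))_{j\in I},\qquad a'_i=(f_i(z_j,s'))_{j\in I},\qquad b_i=(h_i(z_j,s))_{j\in I}.
\]
We have $a'\equiv_N a$ and $a'\ind_N b$. The coordinates $F(z_j,s,s)$ of $a\star b$ are generic and independent over $Ms$, so $a\star b$ is generic in $\G^I$ over $M$. By Lemma \ref{lem:product}, so is $a'\star b=(g_j)_{j\in I}$.

Hence $(g_j)_{j<\kappa}$ is a sequence of generics which is independent over $M$. By local character, there is $J\subseteq\kappa$ with $|J|\le|T|$ such that $ss'$ is independent from the whole sequence over $M\cup\{g_j:j\in J\}$. For $j\notin J$, transitivity gives $g_j\ind_M ss'$, so $g_j$ is generic over $Mss'$. Since $z_jss'\equiv_M zss'$, we are done.
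\end{proof}

For a word $w(x,y)$ and a group $H$, let $\widehat w:H^2\to H^2$ be the map
\[
\widehat w(z,t)=(w(z,t),t).
\]
Here $H^2=H\times H$. We can now state the criterion.

\begin{proposition}\label{prop:criterion}
Let $G$ be a group interpretable in an equational theory, and let $w(x,y)$ be a word such that $w(x,1)=x$ in the free group. Then:
\begin{itemize}
\item[(i)] for every finite index subgroup $H$ of $G$, the set $\widehat w(H^2)$ is syndetic in $H^2$;
\item[(ii)] there is a finite index subgroup $G_w$ of $G$ such that $\widehat w$ is bijective on $Q^2$ whenever $Q$ is a finite quotient of a finite index subgroup of $G_w$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $G=\G(M)$, and let $\mathbf p$ be the principal generic type of $\G^2$. Take generics $z,s,s'\in\G^0$, independent over $M$, and put $t=s's^{-1}$. The expression $F(z,s',s)=w(z,s's^{-1})$ has the form required in Theorem \ref{thm:deform}, and $F(z,s,s)=z$. So $w(z,t)$ is generic over $Mt$. As $t$ is generic over $M$ and both elements lie in $\G^0$, the pair $\widehat w(z,t)$ realizes $\mathbf p|M$. Thus the definable set $\widehat w(\G^2)$ belongs to $\mathbf p$.

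The set of $c\in\G^2$ with $c\,\widehat w(\G^2)\in\mathbf p$ is $M$-definable and contains $(\G^0)^2$. By compactness it contains $\G_w^2$ for some $M$-definable normal subgroup $\G_w$ of finite index. Put $G_w=\G_w(M)$ and $X=\widehat w(G^2)$.

Let $L\le G_w$ be a normal subgroup of finite index in $G$, not necessarily definable. Let $c_1,\dots,c_m$ represent the cosets of $L^2$ in $G_w^2$. The set
\[
Y=G_w^2\cap c_1X\cap\dots\cap c_mX
\]
is defined in $M$ by a formula of $\mathbf p$, so it is syndetic in $G^2$. If $t\in L$, then $w(z,t)\equiv z$ modulo $L$. Consequently $X\cap L^2=\widehat w(L^2)$. In the same way, $X\cap G_w^2=\widehat w(G_w^2)$.

(i) Each $y\in Y$ lies in some $c_iL^2$, and then $c_i^{-1}y\in X\cap L^2$. Hence $Y\subseteq\bigcup_i c_i\,\widehat w(L^2)$, and $\widehat w(L^2)$ is syndetic in $G^2$. Choosing $L\le H$, we see that $\widehat w(H^2)$ is syndetic in $G^2$. The translates that meet $H^2$ are translates by elements of $H^2$, and they cover $H^2$.

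(ii) Fix $y\in Y$. The elements $c_i^{-1}y$ lie in $\widehat w(G_w^2)$ and represent all cosets of $L^2$ in $G_w^2$. So $\widehat w$ is surjective, hence bijective, on $(G_w/L)^2$. Among finite groups, bijectivity of $\widehat w$ passes to subgroups (by injectivity) and to quotients (by surjectivity). Every $Q$ as in the statement is a quotient of a subgroup of $G_w/L$ for a suitable $L$.
\end{proof}

\section{Nonequationality of Groups with Trivial Positive Theory}\label{sec:positive}

We apply the criterion to the word
\[
w_1(x,y):=x^2yx^{-1}y^{-1},
\]
which satisfies $w_1(x,1)=x$. If a group contains elements $z\neq1$ and $t$ with $tzt^{-1}=z^2$, then $w_1(z,t)=1=w_1(1,t)$, so $\widehat w_1$ is not injective. In particular, $\widehat w_1$ is not surjective on $S_3^2$.

\begin{lemma}\label{lem:free}
The set $\widehat w_1(\F_\omega^2)$ is not syndetic in $\F_\omega^2$.
\end{lemma}

\begin{proof}
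Let $c_1,\dots,c_m\in\F_\omega^2$, and choose two basis elements $e,f$ that occur in none of the $c_i$. Let $\pi:\F_\omega\to S_3$ kill all other basis elements and send $(e,f)$ to a pair outside $\widehat w_1(S_3^2)$. Then $\pi$ maps every $c_i\,\widehat w_1(\F_\omega^2)$ into $\widehat w_1(S_3^2)$. So none of these translates contains $(e,f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Suppose that $G$ is interpretable in an equational theory, and let $H$ have finite index in $G$. By Proposition \ref{prop:criterion}(i), for some $m$ the group $H$ satisfies the positive sentence
\[
\exists c_1,d_1,\dots,c_m,d_m\ \forall g,h\ \exists z,t\ \bigvee_{i\le m}\bigl(g=c_i\,w_1(z,t)\ \wedge\ h=d_i\,t\bigr).
\]
By Lemma \ref{lem:free}, this sentence fails in $\F_\omega$. So the positive theory of $H$ is not trivial.
\end{proof}

\section{Acylindrically Hyperbolic Groups}\label{sec:acyl}

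The proof of Theorem \ref{thm:deform} uses equationality in many variables. To prove Theorem \ref{thm:acyl} we return to Lemma \ref{lem:product} with $k=1$. As in \cite{SelaEq,MS}, we consider the values of a word on noncommuting pairs. We need the following results.

\begin{fact}\label{fact:acyl}
Let $G$ be acylindrically hyperbolic.
\begin{itemize}
\item[(a)] $G$ has a largest finite normal subgroup $E(G)$ \cite[Theorem 2.24]{DGO}. The quotient $G/E(G)$ is acylindrically hyperbolic and has no nontrivial finite normal subgroup \cite[Lemma 5.10]{Hull}.
\item[(b)] If $E(G)=1$, then every $\exists\forall\exists$-sentence with parameters in $G$ that holds in $G$ also holds in $G*\Z$ \cite[Theorem 1.3]{AF}.
\end{itemize}
\end{fact}

The next lemma plays the role of the Bass--Serre argument for the word $x^5y^4$ in \cite[Section 4]{MS}. The word $w_1$ allows a short algebraic proof, based on the theorems of Kurosh and Grushko \cite[Chapter IV]{LS}.

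\begin{lemma}\label{lem:freeproduct}
Let $A$ be a group and $\langle e\rangle$ an infinite cyclic group. If $u,v\in A*\langle e\rangle$ satisfy $w_1(u,v)=e$, then $[u,v]=1$.
\end{lemma}

\begin{proof}
The group $H=\langle u,v\rangle$ contains $e$, so $H=\langle e\rangle*L$ for some $L$ by the Kurosh theorem. Suppose, for a contradiction, that $L\neq1$. Apply Grushko's theorem to the epimorphism from the free group on $x,y$ to $H$ given by $x\mapsto u$, $y\mapsto v$. We obtain a basis $\{k,l\}$ of this free group such that $k$ maps to a generator of $\langle e\rangle$ and $l$ to a generator of $L$. So $L\cong\Z/m\Z$ with $m=0$ or $m\ge2$, and $H=\langle x,y\mid l^m\rangle$. Killing $e$, we get
\[
P:=\langle x,y\mid yxy^{-1}=x^2,\ l^m=1\rangle\cong\Z/m\Z .
\]

If $m=0$, then $P$ maps onto $S_3$, which is absurd. Let $m\ge2$, and let $j$ be the exponent sum of $y$ in $l$. The abelianization of $P$ is $\Z/jm\Z$, so $j=\pm1$. Inverting $l$ if necessary, we may assume $j=1$. Let $x$ and $y$ act on $\Z/(2^m-1)\Z$ by $r\mapsto r+1$ and $r\mapsto 2r$. Then $yxy^{-1}$ acts as $x^2$. The element $l$ acts as $r\mapsto2r+c$ for some $c$, so $l^m$ acts as
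\[
r\mapsto 2^mr+(2^m-1)c=r .
\]
This defines an action of $P$ in which $x$ and $y$ do not commute, a contradiction. Hence $H=\langle e\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:acyl}]
Let $M$ be an expansion of an acylindrically hyperbolic group $G$, and suppose that its theory is $1$-equational. Let $\G$ be the group of the monster model, and put $E=E(G)$ and $\bar G=G/E$. By Fact \ref{fact:acyl}, $\exists\forall\exists$-sentences with parameters transfer from $\bar G$ to $\bar G*\langle e\rangle$. In particular, every nontrivial element of $\bar G$ has infinitely many conjugates in $\bar G$, as it does in $\bar G*\langle e\rangle$. This property is elementary, so it holds in $\G/E$ too.

Take generics $z,s,s'$, independent over $M$, with $s\equiv_M s'$. Choose a model $N\supseteq Mz$ with $N\ind_M ss'$, and put
\[
a=sz^2s^{-1},\qquad b=sz^{-1}s^{-1},\qquad a'=s'z^2s'^{-1}.
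\]
Then $ab=szs^{-1}$ is generic over $M$, while $a'\equiv_N a$ and $a'\ind_N b$. By Lemma \ref{lem:product}, the product $a'b$ is generic over $M$. Moreover,
\[
a'b=w_1(u,v),\qquad\text{where }u=s'zs'^{-1}\text{ and }v=ss'^{-1}.
\]
Here $u$ is generic over $M$, so $u\notin E$, and $v$ is generic over $Mu$. If $[u,v]\in E$, then the $Mu$-definable subgroup $\{x:[u,x]\in E\}$ contains a generic element, so it has finite index. Then $uE$ has finitely many conjugates in $\G/E$, which is impossible. Hence $[u,v]\notin E$.

It follows that the definable set $\{w_1(u,v):[u,v]\notin E\}$ is syndetic in $G$. Passing to $\bar G$, we find $c_1,\dots,c_m\in\bar G$ such that
\[
\bar G\models\forall x\ \exists u,v\ \Bigl([u,v]\neq1\ \wedge\ \bigvee_{i\le m}c_ix=w_1(u,v)\Bigr).
\]
The same sentence holds in $\bar G*\langle e\rangle$. Taking $x=e$, we obtain noncommuting $u,v$ with $w_1(u,v)=c_ie$ for some $i$. Since $\bar G*\langle e\rangle=\bar G*\langle c_ie\rangle$, this contradicts Lemma \ref{lem:freeproduct}.
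\end{proof}

\section{Linear and Solvable Groups}\label{sec:linear}

In this section we use the second half of the criterion, for $w_1$ and for
\[
w_2(x,y):=x\cdot yx^{-1}y^{-1}\cdot y^2xy^{-2}.
\]
Again $w_2(x,1)=x$. Call a group \emph{admissible} if $\widehat w_1$ and $\widehat w_2$ are bijective on $Q^2$ for every finite quotient $Q$ of each of its finite index subgroups. Admissibility passes to quotients and to finite index subgroups. By Proposition \ref{prop:criterion}(ii), a group $G$ interpretable in an equational theory has an admissible subgroup of finite index, namely $G_{w_1}\cap G_{w_2}$.

We collect the results from group theory and arithmetic that we need.

\begin{fact}\label{fact:classical}
\leavevmode
\begin{itemize}
\item[(a)] A nonabelian finite simple group whose proper subgroups are all solvable is one of $\PSL_2(q)$, $\Sz(q)$ for some $q$, or $\PSL_3(3)$ \cite[Corollary 1]{Thompson}.
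\item[(b)] The derived length of a solvable subgroup of $\GL_n$ over a field is bounded in terms of $n$ alone (Zassenhaus, see \cite[Chapter 3]{Wehrfritz}).
\item[(c)] A finitely generated solvable group which is not virtually nilpotent has a finite index subgroup that maps onto a group of affine maps $r\mapsto\mu r+c$ of a field which is not virtually nilpotent (Groves, see \cite[Theorem 1.6 and Section 5]{Breuillard}).
\item[(d)] In a finitely generated domain of characteristic zero, the equation $x+y=2$ has only finitely many solutions in units \cite{Lang}.
\end{itemize}
\end{fact}

We also use that a finitely generated domain has finite residue fields and that its maximal ideals intersect in zero.

\begin{lemma}\label{lem:finite}
A finite admissible group is solvable.
\end{lemma}

\begin{proof}
Otherwise some quotient of a subgroup is one of the simple groups in Fact \ref{fact:classical}(a), and this group is admissible. The groups $\PSL_2(q)$ with $q$ even and $\PSL_3(3)$ contain $S_3$, and $\Sz(q)$ contains the Frobenius group of order $20$. In these cases a nontrivial element is conjugate to its square, so $\widehat w_1$ is not injective.

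For odd $q$, the group $\PSL_2(q)$ contains $A_4$. If $z,t\in A_4$ have orders $2$ and $3$, then $w_2(z,t)$ is the product of the three involutions of $A_4$. So $w_2(z,t)=1=w_2(1,t)$, and $\widehat w_2$ is not injective.
\end{proof}

\begin{lemma}\label{lem:solvable}
A finitely generated admissible solvable group is virtually nilpotent.
\end{lemma}

\begin{proof}
Otherwise Fact \ref{fact:classical}(c) gives a finitely generated admissible group $\Gamma$ of affine maps of a field $K$ which is not virtually nilpotent. Let $V\le(K,+)$ be its subgroup of translations and $\Lambda=\Gamma/V\le K^\times$ its group of linear parts. As $\Gamma$ is not virtually abelian, $V\neq0$ and $\Lambda$ contains an element $\lambda$ of infinite order. The ring $R\subseteq K$ generated by $\Lambda$ is a finitely generated domain. Since $\Lambda$ is finitely presented, $V$ is a finitely generated $R$-module.

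We claim that $2-\mu$ and $1-\mu+\mu^2$ are units of $R$ for every $\mu\in\Lambda$. Suppose that one of them lies in a maximal ideal $\mm$. As $V$ is nonzero and torsion-free, Nakayama's lemma gives some $z\in V\setminus\mm V$. Let $t\in\Gamma$ have linear part $\mu$. In additive notation,
\[
w_1(z,t)=(2-\mu)z,\qquad w_2(z,t)=(1-\mu+\mu^2)z,
\]
so $w_i(z,t)\in\mm V$ for some $i$. Since $V/\mm V$ is finite, the group $\Gamma/\mm V$ is polycyclic, hence residually finite. In a finite quotient $Q$ of it where $z$ survives, we have $\widehat w_i(z,t)=\widehat w_i(1,t)$. This contradicts admissibility and proves the claim.

In characteristic zero, the identities $\lambda^k+(2-\lambda^k)=2$ now contradict Fact \ref{fact:classical}(d). In characteristic $p>0$, the element $\lambda$ is transcendental over the prime field $k_0$. By Chevalley's theorem, all but finitely many maximal ideals of $k_0[\lambda]$ lie under a prime of $R$. So only finitely many monic irreducible polynomials in $\lambda$ are units of $R$. On the other hand, for $k$ prime to $p$ the polynomial $1-X^k+X^{2k}$ has at least $k$ distinct roots. These polynomials therefore have infinitely many monic irreducible factors altogether, and by the claim each factor gives a unit of $R$. This is a contradiction.
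\end{proof}

\begin{theorem}\label{thm:quotients}
Let $G$ be a group interpretable in an equational theory. Then $G$ has a finite index subgroup all of whose finite quotients are solvable. If $G$ is finitely generated, then every quotient of $G$ which is linear or virtually solvable is virtually nilpotent.
\end{theorem}

\begin{proof}
Let $H$ be an admissible subgroup of finite index. The first assertion is Lemma \ref{lem:finite}. Suppose that $G$ is finitely generated. A linear image of $H$ lies in $\GL_n(R)$ for a finitely generated domain $R$. Its reductions modulo maximal ideals are finite, hence solvable, and they have bounded derived length by Fact \ref{fact:classical}(b). As the maximal ideals intersect in zero, the image itself is solvable. Now Lemma \ref{lem:solvable} applies in both cases.
\end{proof}

The last step needs only stability. It is a standard observation, which we prove for completeness.

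\begin{lemma}\label{lem:nilpotent}
A finitely generated virtually nilpotent group $G$ with stable theory is virtually abelian.
\end{lemma}

\begin{proof}
Let $H$ be a torsion-free nilpotent normal subgroup of finite index $d$, and suppose that $H$ is not abelian. Choose $a\in Z_2(H)$ and $b\in H$ with $[a,b]\neq1$. The set $B=\{x^d:x\in Z(C_G(b))\}$ is a subgroup of $H$, is definable in $G$, and contains $b^d$. The commutator map $Z_2(H)\times H\to Z(H)$ is a homomorphism in each variable. So $C=\{[a,x]:x\in B\}$ is a free abelian group of finite rank, and it is nontrivial because it contains $[a,b]^d$. The uniformly definable sets
\[
\{[a^{2^n},x]:x\in B\}=\{c^{2^n}:c\in C\}
\]
form an infinite strictly descending chain. This contradicts stability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Clearly (i) implies (ii). If (ii) holds, then $G$ is stable, and it is virtually nilpotent by Theorem \ref{thm:quotients}. So (iii) follows from Lemma \ref{lem:nilpotent}.

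Assume (iii), and let $A_0$ be a normal abelian subgroup of finite index. As $A_0$ is finitely generated, $A=Z(C_G(A_0))$ is a definable normal abelian subgroup of finite index. After naming finitely many elements, including coset representatives for $A$, the group $G$ is bi-interpretable with the $\Z[G/A]$-module $A$ with finitely many constants. Modules are equational \cite{PS}. Equationality is invariant under bi-interpretability and under adding or removing constants \cite{Junker}, so (i) follows.
\end{proof}

\section{Fields}\label{sec:fields}

Let $T$ be equational, let $\K$ be an infinite field definable in $\M^{\eq}$ over $M$, and put $K=\K(M)$. The additive group of an infinite stable field is connected \cite[Theorem 5.10]{Poizat}. So each $\K^n$ has a unique generic type, and this type is invariant under invertible affine maps.

\begin{lemma}\label{lem:etale}
Let $\chi:\K^n\to\K^n$ be a polynomial map over $K$ whose Jacobian determinant is not the zero polynomial. Then $\chi(\K^n)$ contains every element of $\K^n$ that is generic over $M$.
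\end{lemma}

\begin{proof}
Since the image is $M$-definable, it suffices to find one generic element in it. Choose $a\in K^n$ at which the differential $d\chi_a$ is invertible. There is a polynomial map $P(z,t)=\sum_jt^jP_j(z)$ over $K$ with
\[
\chi(a+(t-1)z)=\chi(a)+(t-1)P(z,t),\qquad P(z,1)=d\chi_a(z).
\]
Let $\G=\K^n\rtimes\K^\times$, with product $(v,r)(v',r')=(v+rv',rr')$. The left translations of $\G$ are restrictions of invertible affine maps of $\K^{n+1}$. By Fact \ref{fact:generics}(e), the generic elements of $\G$ are those of $\K^{n+1}$.

Take $z\in\K^n$ and $r,s,s'\in\K$ generic and independent over $M$. Write $\delta(x)=(0,x)$, and consider
\[
F\bigl((z,r),s',s\bigr)=\Bigl(\prod_j\delta(s')^j\,\delta(s)^{-j}\,\bigl(P_j(z),1\bigr)\,\delta(s)^j\,\delta(s')^{-j}\Bigr)\,\delta(r)=\bigl(P(z,s'/s),\,r\bigr).
\]
This has the form required in Theorem \ref{thm:deform}, and $F((z,r),s,s)=(d\chi_a(z),r)$ is generic over $Ms$. So, with $t=s'/s\neq1$, the element $P(z,t)$ is generic over $Mt$. Hence so is $\chi(a)+(t-1)P(z,t)$, which lies in the image of $\chi$.
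\end{proof}

We finish by comparing split and irreducible polynomials, in the spirit of the proof that large stable fields are separably closed \cite{JTWY}.

\begin{proof}[Proof of Theorem \ref{thm:fields}]
Separably closed fields are equational (see \cite{MPZfields}). Conversely, let $K$ be as above, and let $L/K$ be a separable extension of degree $n$. Let $E$ be either of the $K$-algebras $L$ and $K^n$, and fix a basis of $E$. Let $\chi_E:\K^n\to\K^n$ send an element of $E\otimes_K\K$ to the coefficients of its characteristic polynomial. Over the separable closure of $K$, a linear change of variables turns $\chi_E$ into the tuple of elementary symmetric functions, up to signs. Its Jacobian determinant is therefore a nonzero multiple of a Vandermonde determinant, and Lemma \ref{lem:etale} applies.

Let $f$ be a monic polynomial of degree $n$ over $\K$ whose tuple of coefficients is generic over $M$. Its discriminant is nonzero. Taking $E=K^n$, we see that $f$ splits over $\K$. Taking $E=L$, we see that $f$ is the characteristic polynomial of some $\beta\in L\otimes_K\K$. This algebra is a field, because $K\prec\K$. As $f(\beta)=0$ and $f$ splits over $\K$, we get $\beta\in\K$, whence $f=(X-\beta)^n$. So $n=1$.
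\end{proof}

\end{document}
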